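\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}[Cor]{Lemma}
\newtheorem{Prop}[Cor]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Rem}[Cor]{Remark}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\secref#1{\S\ref{#1}}
\def\C{{\mathbb C}} \def\R{{\mathbb R}} \def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}} \def\cP{{\mathcal P}} \def\cY{{\mathcal Y}}
\def\fa{{\mathfrak a}} \def\fd{{\mathfrak d}}
\def\fj{{\mathfrak j}} \def\fm{{\mathfrak m}}
\def\rmP{{\mathrm P}} \def\rmS{{\mathrm S}}
\def\e{\varepsilon}
\def\ltop{\ell^{\mathrm{top}}} \def\lbot{\ell^{\mathrm{bot}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Hironaka's theorem with polynomially many blow-ups}
\author{Claude}
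\date{Autonomous unpublished manuscript}

\subjclass[2020]{14E15, 32S45, 14Q20}
\keywords{Resolution of singularities, cellular maps, effective bounds}

\begin{abstract}
  Hironaka's theorem principalizes an ideal, and resolves the
  singularities of a variety, by a sequence of blow-ups with smooth
  centers. For data of degree $d$ in $\C^n$, the known bound on the
  length of this sequence lies in the Grzegorczyk class
  $\mathcal E^{n+3}$. By contrast, the Yomdin-Gromov lemma and its
  complex analog use polynomially many charts.

  We prove that polynomially many blow-ups suffice, in every fixed
  dimension $n$. The centers are smooth and irreducible, and lie over
  the zero set of the ideal, respectively over the singular locus of
  the variety. The proof is an induction over a triangular system of
  coordinates that persists through all the blow-ups.
\end{abstract}
\maketitle

\section{Resolution of singularities and its complexity}

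We call a sequence of blow-ups
\begin{equation}
  \C^n=X_0\longleftarrow X_1\longleftarrow\cdots\longleftarrow X_N=X
\end{equation}
\emph{admissible} if every center is smooth and irreducible, and has
normal crossings with the \emph{boundary}, i.e. the union of the
exceptional divisors created so far. As usual, a smooth hypersurface
not contained in the boundary may serve as a center, and blowing it up
only adds it to the boundary. We call $N$ the \emph{length} and write
$\pi:X\to\C^n$ for the composition. The \emph{log discrepancy} $A(E)$
of a boundary component $E$ is one plus the order of the Jacobian of
$\pi$ along $E$.

\begin{Thm*}[Hironaka \cite{hironaka}]
  Let $\fa\subset\C[x_1,\ldots,x_n]$ be a nonzero ideal with zero set
  $Z$, and let $Y\subsetneq\C^n$ be a pure-dimensional variety, smooth
  outside $Z$. There is an admissible sequence such that
  \begin{enumerate}
  \item all centers lie over $Z$, and the boundary of $X$ is $\pi^{-1}(Z)$;
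  \item the ideal $\fa\cO_X$ is locally principal;
  \item the closure of $\pi^{-1}(Y\setminus Z)$ is smooth and
    transversal to all strata of the boundary.
  \end{enumerate}
\end{Thm*}

The Yomdin-Gromov lemma \cite{yomdin,gromov} can be seen as a
substitute for this theorem in which one can count the charts. Its
applications in dynamics and in Diophantine geometry depend on how the
count grows with the degree. Gromov's argument gives polynomial
growth, and Binyamini and Novikov \cite{bn:yg} showed that the
induction behind it runs smoothly once the charts are required to be
\emph{cellular}, i.e. triangular. In \cite{bn:ccs} they also obtained a
local form of resolution with polynomially many complex cells. These
charts overlap and may be ramified. In this paper we prove a
polynomial bound for Hironaka's theorem itself.

\begin{Rem}[On the known bounds]
  Constructive versions of Hironaka's proof were given by Villamayor
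  \cite{villamayor}, Bierstone and Milman \cite{bm} and W\l odarczyk
  \cite{wlodarczyk}. Bierstone, Grigoriev, Milman and W\l odarczyk
  \cite[Theorem~6.4.2]{bgmw} bounded the number of blow-ups, for data
  of degree $d$ in $\C^n$, by a function in the Grzegorczyk class
  $\mathcal E^{n+3}$; see also \cite{bgmw2}. For comparison, every
  tower of exponentials of fixed height lies in $\mathcal E^3$.
  Blanco \cite{blanco} obtained a bound in $\mathcal E^3$ in a monomial
  case, and polynomial bounds are known for curves
  \cite{teitelbaum}. We know of no polynomial bound in the literature
  for general $n$.
\end{Rem}

\subsection{Statement of the main result}

For $D\ge2$ we write $\poly(D)$ for a quantity bounded by $D^{C}$,
where $C$ depends only on $n$. The constants in $O(\cdot)$ also depend
only on $n$.

\begin{Thm}\label{thm:main}
  In Hironaka's theorem, suppose that $\fa$ is generated by
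  polynomials of degree at most $d$ and that $\deg Y\le d$, where
  $d\ge2$. Then the sequence can be chosen so that its length, and the
  log discrepancies of all boundary components, are $\poly(d)$.
\end{Thm}

The singular locus of $Y$ is defined by equations of degree at most
$nd$. Hence $Y$ has an embedded resolution by $\poly(d)$ blow-ups
which is an isomorphism over the complement of the singular locus. The
curve $y^2=x^d$ already needs $\lfloor d/2\rfloor$ blow-ups, so the
growth cannot be slower than polynomial.

\begin{Cor}\label{cor:projective}
  A nonzero ideal sheaf on $\PP^n$ generated by forms of degree at
  most $d$ is principalized by $\poly(d)$ admissible blow-ups with
  centers over its zero set. An irreducible variety $Y\subsetneq\PP^n$
  of degree at most $d$ becomes smooth and transversal to the boundary
  after $\poly(d)$ admissible blow-ups with centers over a proper
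  closed subset of $Y$.
\end{Cor}

\begin{Rem}
  As in \cite{bgmw}, the centers need not lie in the strict transform
  of $Y$. Unlike \cite{bgmw}, our sequence depends on choices and is
  not functorial, and we treat only the ambient spaces $\C^n$ and
  $\PP^n$. We do not estimate the exponent $C$ or the running time of
  an algorithm.
\end{Rem}

\section{Why is the count difficult?}

The standard algorithms lower the order of an ideal one unit at a
time. Each step solves a problem in lower dimension, whose input is
the output of the previous step. A polynomial loss at every step is
therefore fatal. Jung's method \cite{jung}, used in higher dimension
in \cite{adj,bp}, calls the inductive hypothesis only once: one
resolves a discriminant and then works along the fibers of a
projection. Two difficulties arise.

First, a blow-up of the base pulls back to the blow-up of a cylinder,
which does not lie over $Z$. We avoid this by treating the equations
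$t_i$ of the boundary components as independent variables, placed
before all the others. Thus we pass to a torus bundle over $X$; Cox
constructions of this kind are used in resolution by W\l odarczyk
\cite{wlodarczyk:cox}. If an ideal contains a monomial in $t$, then so
does the ideal generated by the discriminants of its members. Jung's
induction can then be run without leaving the boundary. The strata of
$Z$ are added to the boundary in at most $n$ rounds.

Second, the work along the fibers must be done by ordinary blow-ups. A
root may have about $\log d$ successive fractional exponents, and many
roots may interact. Losing a factor $\poly(d)$ for each exponent would
already be too much. We choose the centers by an extension of Goward's
rule \cite{goward} for monomial ideals, and show in
\secref{sec:weights} that the losses telescope.

\section{Cellular models}

\subsection{Charts}

A \emph{model} is the last variety $X$ of an admissible sequence, and
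an \emph{extension} of $X$ is obtained by continuing the sequence. Let
$E_1,\ldots,E_N$ be the boundary components. Let $\hat X\to X$ be the
fiber product of the line bundles $\cO(E_i)$ with their zero sections
removed. The canonical sections become functions $t_1,\ldots,t_N$ on
$\hat X$, and $t:\hat X\to\C^N$ is a submersion. Outside the boundary,
$(t,x)$ is an open embedding. We identify ideals and subvarieties of
$X$ with their torus-invariant pullbacks. A germ on $\hat X$ is
\emph{monomial} if it equals $t^a$ times a unit.

Let $(t,y)$ be local coordinates on $\hat X$ in which the next center
is given by $t_i=0$ ($i\in I$) and $y_j=0$ ($j\in I'$). On the next
torus bundle we have coordinates $(t',y')$, with a new boundary
coordinate $t_0'$, where
\begin{equation}\label{eq:blowup}
  t_i=t_0't_i'\quad(i\in I),\qquad y_j=t_0'y_j'\quad(j\in I').
\end{equation}
The other coordinates are unchanged, and the $t_i',y_j'$ in
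\eqref{eq:blowup} have no common zero.

\begin{Def}
  A \emph{cellular chart} at $p\in\hat X$ is a system of local
  coordinates $(t,z)$, not necessarily vanishing at $p$, with
  \begin{equation}
    z_j=g_j/t^{a_j},\qquad g_j\in\C[x_1,\ldots,x_j],\qquad j=1,\ldots,n.
  \end{equation}
  A model is \emph{cellular of complexity $D$} if all $A(E_i)\le D$,
  and there is a set $\cP$ of at most $D$ polynomials of degree at
  most $D$ such that every point has a cellular chart with all
  $g_j\in\cP$.
\end{Def}

We may assume that $t^{a_j}$ involves only the $t_i$ vanishing at $p$.
Its exponents are then at most $D^2$, since
$\ord_Eg\le A(E)\deg g$ (see \cite[Proposition~9.5.13]{lazarsfeld}).
Also, the order of $t_1\cdots t_N$ along a boundary component $E$ of
an extension is at most $A(E)$.

A germ has \emph{level $j$} if it depends only on $t,z_1,\ldots,z_j$.
Equivalently, outside the boundary it is locally a function of
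$t,x_1,\ldots,x_j$. So this notion is independent of the chart and is
preserved by pullback. The derivative $\partial x_j/\partial z_j$ has
no zeros outside the boundary, hence is monomial. Its order along
$E_i$ is independent of the chart, so it is a unit times a globally
defined monomial $r_j$. Thus locally
\begin{equation}\label{eq:affine}
  x_j=c+r_jz,
\end{equation}
where $c$ has level $j-1$ and $z$ is a level $j$ coordinate that can
replace $z_j$. Computing $dt\wedge dx$ gives
\begin{equation}\label{eq:discrepancy}
  A(E)=\sum\nolimits_j\ord_Er_j.
\end{equation}

The first lemma spares us from ever counting blow-ups directly.

\begin{Lem}\label{lem:length}
  A cellular model of complexity $D$ has length $\poly(D)$.
\end{Lem}
\begin{proof}
  Take a chart at a general point of $E_i$. The $z_j$ are
  algebraically independent on $\{t_i=0\}$. So $\ord_{E_i}$ restricts
  on $\C(g_1,\ldots,g_n)$ to the monomial valuation with weights
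  $\ord_{E_i}g_j\le D^2$. There are $\poly(D)$ choices for the $g_j$ and
  the weights. Each such valuation has at most
  $[\C(x):\C(g)]\le D^n$ extensions to $\C(x)$.
\end{proof}

\begin{Lem}\label{lem:loj}
  Let $X$ be cellular of complexity $D$ and $\tau=t_1\cdots t_N$. Let
  $f_i$ be polynomials of degree at most $D$ whose common zeros on $X$
  lie in the boundary. Then locally on $\hat X$ we have
  $\max|f_i|\ge\mathrm{const}\cdot|\tau|^T$, with a positive constant
  and $T=\poly(D)$.
\end{Lem}
\begin{proof}
  Work in a small closed polydisc of a chart. Using the torus action,
  fix the values of the $t_i$ that do not vanish at its center. The
  equations $g_j(x)=t^{a_j}z_j$ have finitely many solutions $x$ for
  general $(t,z)$. So the graph of $x(t,z)$ is the closure of a union
  of cells in a cylindrical decomposition adapted to these equations
  and to the polydisc. In a bounded number of variables, cylindrical
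  decomposition and quantifier elimination increase degrees only
  polynomially \cite{bpr}. Hence the positive function
  $s\mapsto\min\{\sum|f_i|^2:|\tau|\ge s\}$ is semialgebraic of degree
  $\poly(D)$, and its order at $s=0$ is $\poly(D)$.
\end{proof}

\subsection{A game with linear forms}\label{sec:game}

A \emph{position} is a set of at most $n+1$ linearly independent
vectors, called \emph{vertices}. We are given an initial position and
a finite set of linear forms which is a \emph{chain}: the difference
of any two is nonnegative on all vertices or nonpositive on all of
them. A form is \emph{active} if it is positive on some vertex of the
current position and negative on another. Let $\ltop$ and $\lbot$ be
the largest and the smallest active forms.

A \emph{move} chooses a vertex $u$ maximizing $\lbot$ and a vertex $v$
minimizing $\ltop$. It adds the vertex $u+v$, and removes $u$, or $v$,
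or both. Every active form \emph{crosses} the edge $(u,v)$, i.e.
$\ell(u)>0>\ell(v)$. So a move does not increase $\max\ell$ or
$\max(-\ell)$ for an active form $\ell$. Inactive forms stay inactive.
The following lemma is proved in \secref{sec:game-proof}.

\begin{Lem}\label{lem:game}
  Let $L\ge2$. Suppose that the values of each form on the initial
  position lie in $[-L,L]$ and have a common denominator at most
  $L$. Then the number of moves, and the coordinates of all vertices
  in the initial basis, are $\poly(L)$. For a single form this remains
  true if vertices may be deleted between moves.
\end{Lem}

\begin{Lem}\label{lem:monomials}
  Let $X$ be cellular of complexity $D$, and let $M\ge2$. By blowing
  up strata of the boundary one obtains a cellular extension of
  complexity $\poly(DM)$ on which, of any two monomials in
  $t_1,\ldots,t_N$ with exponents at most $M$, one locally divides the
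  other. The coordinates $z_j$ of its charts are pulled back from $X$.
\end{Lem}
\begin{proof}
  First blow up all strata in order of increasing dimension. The
  boundary now splits into $n$ smooth, possibly disconnected,
  divisors. So any sequence of subdivisions of edges $(u,v)$ of
  $\R^n_{\ge0}$ at $u+v$ is realized by blow-ups of strata. Log
  discrepancies are additive under these subdivisions, and charts pull
  back by \eqref{eq:blowup}. After replacing $M$ by $nM$, it suffices
  to subdivide $\R^m_{\ge0}$, $m\le n$, using vertices of norm
  $\poly(M)$, so that no integral form with coefficients in $[-M,M]$
  crosses an edge.

  We use induction on $m$. Divide each form with nonzero last
  coefficient by that coefficient. Apply the inductive hypothesis to
  the differences of these normalized forms, and to the remaining
  forms. The normalized forms are now a chain on every cone. Among the
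  edges crossed by the largest number of them, subdivide one that
  maximizes $\min\ell(u)+\min|\ell(v)|$, where the minima are over the
  crossing forms. This is a move in every cone containing the
  edge. Repeat, and apply Lemma~\ref{lem:game}.
\end{proof}

\section{Proof of the main theorem}

We first stratify $Z$. Put $Z_{n-1}=Z$, and suppose that $Z_k$ has
dimension at most $k$ and is finite over the space of
$x_1,\ldots,x_{k+1}$. After a linear change of these coordinates it is
finite over the space of $x_1,\ldots,x_k$. Let $S_k$ be the union of
its $k$-dimensional components. For $j>k$ let
$h_j\in\C[x_1,\ldots,x_k,x_j]$ be the reduced equation of the
projection of $S_k$, and write $h_j'=\partial h_j/\partial x_j$. Let
$Z_{k-1}$ be the union of the other components of $Z_k$ and of
$S_k\cap\{\prod h_j'=0\}$. Near each point of $S_k\setminus Z_{k-1}$,
the set $S_k$ is the manifold $h_{k+1}=\dots=h_n=0$. By B\'ezout's
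theorem all these data have degree $\poly(d)$.

We prove the following statements, by induction on $j$ and on $k$.
\begin{description}
\item[$\rmP_j$] Let $X$ be cellular of complexity $D$ and
  $\tau=t_1\cdots t_N$. Let $J$ be an ideal generated by functions
  $\tau^bg$ with $g\in\C[x_1,\ldots,x_j]$ and $b,\deg g\le D$, one of
  which is a power of $\tau$. Then $J$ becomes locally principal on a
  cellular extension of complexity $\poly(D)$, with all centers in the
  boundary. For $i>j$ the coordinates $z_i$ of its charts are pulled
  back from $X$.
\item[$\rmS_k$] There is a cellular model of complexity $\poly(d)$
  with boundary $\pi^{-1}(Z_k)$.
\end{description}
The statements $\rmP_0$ and $\rmS_{-1}$ are trivial, as
$Z_{-1}=\emptyset$.

\subsection{The step $\rmP_{j-1}\implies\rmP_j$}

Write $x=x_j$, $r=r_j$ and $\partial=\partial/\partial x_j$. The
\emph{base locus} is the set where $J$ is not principal. It lies in
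the boundary and has codimension at least two.

\subsubsection{Reduction to a monomial discriminant}\label{sec:disc}

Let $H$ be the space of all $\tau^{D^2+1}h(x)$ with $\deg h\le D$. Let
$V$ be the span of $H$ and of the generators of $J$. Consider the
polynomials in $x$
\begin{equation}
  \Pi=F\cdot\prod_{l=0}^{D-1}\partial^lF_0\cdot\prod_gG_g,
  \qquad F,F_0\in V,\quad G_g\in\C g+H,
\end{equation}
where $g$ runs over $\cP\cap\C[x_1,\ldots,x_j]$. For each $\Pi$ of the
generic degree, multiply its discriminant by its leading
coefficient. These products generate an ideal
$\fd\subset\C[\tau,x_1,\ldots,x_{j-1}]$. It is invariant under
rescaling of $\tau$, so it has generators $\tau^bg$ of degree
$\poly(D)$. Taking $F,F_0,G_g$ generic in $H$, we see that one of the
products is a nonzero constant times a power of $\tau$. By
$\rmP_{j-1}$ we make $\fd$ locally principal on an extension $X^0$.

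Fix a boundary point $p_0\in\hat X^0$, and let $t_1,\ldots,t_k$ be the
boundary coordinates vanishing there. For generic $\Pi$, the leading
coefficient and the discriminant are monomial at $p_0$. The
Abhyankar-Jung theorem \cite{pr} says that a monic polynomial with
holomorphic coefficients and monomial discriminant splits after
adjoining roots of $t_1,\ldots,t_k$. So on such a ramified cover the
roots of $\Pi$ are functions of level $j-1$, with poles only on the
boundary. Any two of them differ by $t^\gamma$ times a unit, for a
rational vector $\gamma$. From now on germs may live on this cover,
and valuations are extended to it.

The entries of $\gamma$ are $\poly(D)$ in absolute value, since this
holds for the exponents of the discriminant and of the leading
coefficient. Their denominators are at most $(\deg\Pi)^2$, since the
Galois group of the cover permutes the pairs of roots. For a fixed
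root $\beta$, the exponents of the differences $\alpha-\beta$ are
totally ordered componentwise, because
$(\alpha-\beta)-(\alpha'-\beta)$ is monomial.

Call a vector \emph{$R$-bounded} if its entries have absolute values
and denominators at most $R$. Choose $R=\poly(D)$ so that the
difference of any two vectors among the $\gamma$ and the exponent of
$r$ is $R$-bounded. Let $M$ be a power of two with $nR^2\le M\le2nR^2$.

If $p$ is a point over $p_0$ on an extension, each boundary component
$v$ through $p$ has a \emph{weight}
$w(v)=(\ord_vt_1,\ldots,\ord_vt_k)$. By Lemma~\ref{lem:monomials} we
pass to an extension $X^1$ such that, for all $p_0$ and all $p_1$ over
$p_0$, each of the linear functions
\begin{equation}\label{eq:signs}
  \langle\gamma,w\rangle\quad(\gamma\text{ is $R$-bounded}),\qquad
  w_i-2^lw_{i'}\quad(1\le2^l\le M)
\end{equation}
is nonnegative or nonpositive on the cone $\sigma$ spanned by the
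weights at $p_1$.

We will now blow up components of the base locus. A \emph{thread} is a
finite sequence $p_0,p_1,\ldots$ of points on the successive torus
bundles, each mapping to the previous one. We ignore the blow-ups
whose centers miss the thread. The centers will not depend on
$\Pi$. So, given a thread, we may choose first $F_0,G_g$ and then $F$
generic with respect to all its points.

\subsubsection{Ordinary points}

Call a point $p$ of a thread \emph{ordinary} if $\Pi$ has a root
$\alpha^*$, which is not a root of $F$, such that $(x-\alpha^*)/r$ is
holomorphic at $p$, and for every root $\alpha$ of $F$ either
$(\alpha-\alpha^*)/r$ or its inverse is holomorphic at $p$. Here $r$
refers to the model containing $p$.

The point $p_1$ is ordinary. Indeed, the chart at $p_0$ has
$z_j=g/t^a$, pulled back from $X$, and $t^a\tau$ divides all elements
of $H$. So $G_g/t^a$ has unit derivative in $z_j$. By
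\eqref{eq:affine} it is a polynomial in $z$, and its reduction at
$p_0$ is nonconstant. By Gauss's lemma it is a product of primitive
linear factors, and one of them has a unit coefficient of $z$. This
factor gives $\alpha^*$. The second condition follows from
\eqref{eq:signs}.

Let $p$ be an ordinary point of the base locus. Each factor $x-\alpha$
of $F$ is either monomial, possibly with poles, or $r$ times a germ
vanishing at $p$. Therefore
\begin{equation}\label{eq:weierstrass}
  F=t^b\cdot\text{unit}\cdot\prod_{i=1}^\mu\frac{x-\alpha_i}r,
  \qquad 1\le\mu\le D,
\end{equation}
where the $\mu$ factors vanish at $p$. By genericity $t^b$ is the
greatest common divisor of $V$, and $F_0/t^b$ also has order $\mu$ in
$z$ at $p$. By the implicit function theorem,
\begin{equation}\label{eq:contact}
  (r\partial)^{\mu-1}F_0/t^b=\text{unit}\cdot y,\qquad y=(x-\beta)/r,
\end{equation}
where $\beta$ is a single-valued root of $\Pi$ and $y(p)=0$. For each
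root $\alpha$ of $F$ write
$(\alpha-\beta)/r=t^{\phi_\alpha}\e_\alpha$ with $\e_\alpha$ a
unit. The $\phi_\alpha$ are totally ordered. They are nonnegative and
nonzero for $\alpha_1,\ldots,\alpha_\mu$, and nonpositive for the
other roots. They are the same for all generic $F$.

We record two facts. First, $(r\partial)^{\mu-1}F/t^b$ lies in the
ideal generated by the $\mu$ factors in \eqref{eq:weierstrass}. So if
a valuation $\xi$ is nonnegative on germs at $p$, and $F$ is generic
for $\xi$, then \eqref{eq:contact} gives
\begin{equation}\label{eq:no-better}
  \xi(x-\beta)\ge\min_{i\le\mu}\xi(x-\alpha_i).
\end{equation}
Second, let $q$ be the least common denominator of $\phi_\alpha$. The
Galois group at $p$ permutes the roots with this exponent, and
\begin{equation}\label{eq:galois}
  \text{it multiplies $\e_\alpha(p)$ by all $q$-th roots of unity.}
\end{equation}

\subsubsection{Stages}\label{sec:stages}

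At $p$ we start a game, which we call a \emph{stage}. Let $p'$ be $p$
or a later point of the thread. Let $r'$ be the monomial $r_j$ of its
model, and $y'=(x-\beta)/r'$. The vertices at $p'$ are the boundary
components through $p'$, together with one more vertex $e$ if
$y'(p')=0$. We set $w(e)=0$. To each root $\alpha$ of $F$ we attach
the form with $\ell_\alpha(e)=1$ and
$\ell_\alpha(v)=\ord_v(r'/(\alpha-\beta))$. Thus
\begin{equation}\label{eq:factor}
  \frac{x-\alpha}{r'}=y'-\text{unit}\cdot\prod_{v\ne e}t_v^{-\ell_\alpha(v)}.
\end{equation}
An edge $(u,v)$ stands for the germ $t_u=t_v=0$, where $t_e=y'$. By
\eqref{eq:blowup}, blowing up an edge keeps $y'$ a coordinate, and
changes the vertices, forms and weights exactly as in
\secref{sec:game}.

Assume for now that all blow-ups along the thread are moves.
Initially the active roots are $\alpha_1,\ldots,\alpha_\mu$. By
induction on the moves,
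\begin{equation}\label{eq:below-one}
  \ell(v)<1\qquad\text{for every active form $\ell$ and every vertex $v\ne e$,}
\end{equation}
and the same holds for the vertex created by a move at which $\ell$ is
active. The stage \emph{ends} as soon as
\begin{enumerate}
\item[(a)] no root is active; or
\item[(b)] fewer than $\mu$ roots are active and $\ltop$ is integral.
\end{enumerate}

\begin{Lem}\label{lem:stage-end}
  Suppose that a stage ends at a point $p'$ of the base locus. Then
  $p'$ is ordinary, so a new stage starts there, with some number
  $\mu'$ in place of $\mu$. We have $\mu'<\mu$. Moreover $\mu'\le\mu/q$,
  where $q$ is the denominator of a form $\ell$ that was active at all
  moves of the stage. In case \textup{(a)} this form vanishes on the
  final position. In case \textup{(b)} it is $\ltop$, and $q=1$.
\end{Lem}
\begin{proof}
  In case (b), the active forms are nonpositive on all $v\ne e$ by
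  \eqref{eq:below-one}, and $e$ is a vertex. So $p'$ is ordinary with
  $\alpha^*=\beta$, and $\mu'$ is the number of active roots.

  In case (a), $p'$ is again ordinary with $\alpha^*=\beta$. If an
  inactive form does not vanish on all vertices, then its factor
  \eqref{eq:factor} is monomial. As $F$ is not monomial, some form
  $\ell$ vanishes on all vertices, and $y'(p')\ne0$. This form was
  active at the last move, for otherwise it would vanish on an edge
  crossed by a comparable form. The roots counted by $\mu'$ satisfy
  $(\alpha-\beta)/(x-\beta)=1$ at $p'$. So they have the same
  $\phi_\alpha$ and the same $\e_\alpha(p)$, and we take $\ell$ to be
  their form. Now \eqref{eq:galois} gives $q\mu'\le\mu$. Finally,
  $\mu'=\mu$ would contradict \eqref{eq:no-better} for
  $\xi=\ord_{p'}$.
\end{proof}

\subsubsection{Choice of the center}

Suppose that all blow-ups after $X^1$ have been moves along every
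thread. Then a stage is running at every point of the base locus. We
must find a global center with the same property.

For a divisorial valuation $\xi$ on the current torus bundle, let
$d_1(\xi)\ge\dots\ge d_D(\xi)$ be the numbers $\xi((x-\alpha)/r')$,
where $\alpha$ runs over the roots of an $F\in V$ generic for
$\xi$. They are read off the Newton polygon of
$l\mapsto\min_{F\in V}\xi((r'\partial)^lF)$, so they involve no
choices. We attach two numbers $\nu,\theta$ to each codimension two
component $\Gamma$ of the base locus.
\begin{itemize}
\item Suppose that $\Gamma$ lies in only one boundary component
  $v$. By \eqref{eq:factor}, the number $\nu$ of positive $d_i(\xi)$
  is the same for all $\xi$ with center $\Gamma$. We put
  $\theta=1+\sup d_\nu(\xi)/\xi(t_v)$, the supremum being over these
  $\xi$.
\item Suppose that $\Gamma$ lies in two boundary components $u,v$. On
  the valuations that are monomial in $t_u,t_v$ along $\Gamma$, the
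  $d_i$ are the functions $\min(0,-\ell_\alpha)$. Let $\nu$ be the
  number of those that are not linear. They determine the forms
  crossing the edge, say with $\ell(u)>0>\ell(v)$. We put
  $\theta=\min\ell(u)+\min|\ell(v)|$, the minima being over these
  forms.
\end{itemize}
\emph{We blow up a component with lexicographically largest
  $(\nu,\theta)$.}

\begin{Lem}\label{lem:rule}
  If the base locus is nonempty then it has a component of codimension
  two. The chosen component is an admissible center, and blowing it up
  is a move at each of its points.
\end{Lem}
\begin{proof}
  Fix a point $p'$ of the base locus. By \eqref{eq:factor} and the
  genericity of $F$, every crossed edge is a branch of the base locus
  at $p'$. This proves the first claim. Any other branch of
  codimension two lies in a single boundary component $v$, is not
  contained in $\{y'=0\}$, and is cut out there by the factor
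  \eqref{eq:factor} of an active root with $\ell_\alpha(v)=0$. Call
  such branches \emph{curved}.

  Let $\xi$ be centered on a curved branch or on an edge $(e,v)$. We
  claim that
  \begin{equation}\label{eq:some-active}
    \xi(x-\alpha)\le\xi(x-\beta)\qquad\text{for some active root }\alpha.
  \end{equation}
  Otherwise $(\alpha-\beta)/(\alpha'-\beta)=1$ on the branch, for all
  active $\alpha,\alpha'$. These ratios have level $j-1$, and the
  branch is generically a graph in the $y'$ direction inside
  $\{t_v=0\}$. So they equal $1$ on all of $\{t_v=0\}$. Thus the active
  roots have the same $\phi_\alpha$ and the same $\e_\alpha(p)$. By
  \eqref{eq:galois} their common form is integral. Since the stage has
  not ended, all $\mu$ roots are active. This contradicts
  \eqref{eq:no-better}.

  By \eqref{eq:some-active}, the value of $\nu$ for a curved branch is
  less than the number of active roots. For an edge, $\nu$ is the
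  number of roots crossing it. So $\nu$ is largest exactly on the
  edges crossed by all active roots. For such an edge $(u,v)$ we have
  \begin{equation}
    \theta=\lbot(u)-\ltop(v).
  \end{equation}
  This is clear if $u\ne e$. If $u=e$, normalize $\xi(t_v)=1$. Then
  $d_\nu(\xi)=-\ltop(v)$ when $\xi(y')$ is large. A larger value of
  $d_\nu(\xi)$ would force $\xi(y')=-\ltop(v)$ by \eqref{eq:factor},
  contradicting \eqref{eq:some-active}.

  Hence every branch of the chosen component at $p'$ is the edge of a
  move. Different edges lie in different sets of boundary components,
  so an irreducible variety has at most one such branch. The component
  is therefore smooth and has normal crossings with the boundary.
\end{proof}

\subsubsection{Finishing up: the complexity stays bounded}

The following estimate is proved in \secref{sec:weights}.

\begin{Prop}\label{prop:weights}
  Along every thread, the weights of all vertices are $\poly(D)$.
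\end{Prop}

If a vertex $v$ is created while the root $\alpha$ is active, then
$\ord_vr'<1+\ord_v(\alpha-\beta)$ by \eqref{eq:below-one}. The
monomials $r_i$ with $i\ne j$ are pulled back from $X^0$. So
$A(v)=\poly(D)$ by \eqref{eq:discrepancy} and
Proposition~\ref{prop:weights}.

It remains to exhibit charts. Only $z_j$ has changed. Let $p'$ be a
point on a thread along which a stage has started, and consider the
last such stage. By \eqref{eq:contact}, $\partial^{\mu-1}F_0$ is a
monomial $t^a$ times a germ with unit derivative in $y'$. By
genericity $t^a$ divides all of $\partial^{\mu-1}V$. Fix a basis of
$V$ consisting of functions $\tau^bg$. For one of them the quotient
$\tau^b\partial^{\mu-1}g/t^a$ also has unit derivative in $y'$, and it
can serve as $z_j$. So it is enough to add to $\cP$ the $\poly(D)$
polynomials $\partial^lg$.

All models in the process are thus cellular of complexity $\poly(D)$,
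with one bound for all of them. By Lemma~\ref{lem:length} the process
stops, and by Lemma~\ref{lem:rule} the base locus is then empty. This
proves $\rmP_j$.

\subsection{The step $\rmS_{k-1}\implies\rmS_k$}\label{sec:strata}

Let $X$ be given by $\rmS_{k-1}$, and let $\tau$ be the product of its
boundary coordinates. On any extension, let $\tilde S$ denote the
closure of $\pi^{-1}(S_k\setminus Z_{k-1})$. We will arrange that at
each point of $\tilde S$ there is a cellular chart in which
\begin{equation}\label{eq:goal}
  \tilde S=\{z_{k+1}=\dots=z_n=0\}.
\end{equation}
Then, by \eqref{eq:blowup}, blowing up the components of $\tilde S$
proves $\rmS_k$. Outside the boundary we can use the chart
$x_1,\ldots,x_k,h_{k+1},\ldots,h_n$. So we consider only boundary
points of $\tilde S$. We write $x'=(x_1,\ldots,x_k)$.

\subsubsection{Separating the sheets}

By Lemma~\ref{lem:loj}, locally on $\tilde S$ we have
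$|h_j'|\ge\mathrm{const}\cdot|\tau|^T$ with an integer
$T=\poly(d)$. Apply $\rmP_n$ to the product of the ideals
$(h_j',\tau^{T+1})$ and $(h_j,\tau^{2T+3})$, $j>k$. Each of them
becomes locally principal. At a boundary point of $\tilde S$, the
first must be generated by $h_j'$ and the second by
$\tau^{2T+3}$. Hence
\begin{equation}\label{eq:hensel}
  h_j'\text{ is monomial},\qquad \tau\text{ divides }\e_j:=h_j/(h_j')^2.
\end{equation}
In particular $\partial h_j/\partial z_j$ is monomial. So locally, and
outside the boundary, $h_j$ is injective as a function of $z_j$. It
follows that the projection of $\tilde S$ to $(t,z_1,\ldots,z_k)$ is
injective there.

\subsubsection{Making $\tilde S$ a graph}

Every $g$ in the current set $\cP$ satisfies on $S_k$ a monic equation
$\sum_ic_i(x')g^i=0$ of degree $\poly(d)$. If $z_j=g/t^a$, this reads
\begin{equation}\label{eq:relation}
  \sum\nolimits_ic_i(x')\,t^{ia}z_j^i=0\qquad\text{on }\tilde S.
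\end{equation}
Let $\tau_1$ be the product of the current boundary coordinates. Choose
$T_1=\poly(d)$ such that all the monomials $t^{ia}$ divide
$\tau_1^{T_1}$. Apply $\rmP_k$ to the product of all the ideals
$(c_i,\tau_1^{T_1})$, and then apply Lemma~\ref{lem:monomials}. The
coordinates $z_j$ with $j>k$ do not change.

Now each $c_i$ is locally monomial or divisible by the leading
coefficient in \eqref{eq:relation}, and one coefficient in
\eqref{eq:relation} divides all the others. After dividing by it, we
see that the projection of each germ of $\tilde S$ to
$(t,z_1,\ldots,z_k)$ is finite. It is generically injective, and its
target is smooth of the same dimension. So it is an isomorphism, and
$\tilde S$ is given by equations $z_j=\gamma_j$, $j>k$, where
$\gamma_j$ has level $k$.

\subsubsection{Straightening the graph}

It remains to replace $z_j-\gamma_j$ by a polynomial divided by a
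monomial. For $i>k$, the polynomial $h_i(x',\cdot)$ has the root
$s_i=x_i+h_i'\psi_i$, where $\psi_i$ is the small solution of
\begin{equation}
  \e_i+\psi_i+\sum_{l\ge2}\frac1{l!}\frac{\partial^lh_i}{\partial x_i^l}
  (h_i')^{l-2}\psi_i^l=0.
\end{equation}
This solution is a power series in $\e_i$ whose $l$-th coefficient is
a polynomial in $x$ of degree $l\cdot\poly(d)$. By \eqref{eq:hensel}
the root $s_i$ is holomorphic. It has level $k$ and equals $x_i$ on
$\tilde S$. So if $z_j=g/t^a$, then
$g(x',s_{k+1},\ldots,s_j)=t^a\gamma_j$.

Choose $L=\poly(d)$ such that $t^a$ divides $\tau^{L-1}$ in all
charts. Let $\tilde s_i$ be obtained from $s_i$ by dropping the terms
of degree at least $L$ in $\e_i$. Then
\begin{equation}
  g(x)-g(x',\tilde s_{k+1},\ldots,\tilde s_j)=t^a(z_j-\gamma_j+\tau\rho),
\end{equation}
where $\rho$ is holomorphic and vanishes on $\tilde S$. Multiplying by
a suitable power of the monomial germ $h'_{k+1}\cdots h'_j$, we get a
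polynomial in $x_1,\ldots,x_j$ of degree $\poly(d)$. It depends only
on $g$ and $j$. After adding these polynomials to $\cP$ we have charts
satisfying \eqref{eq:goal}. This proves $\rmS_k$.

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:projective}}

\subsubsection{Principalization}\label{sec:principal}

Take the model given by $\rmS_{n-1}$. Let $T$ be given by
Lemma~\ref{lem:loj} for the generators of $\fa$, and apply $\rmP_n$ to
$\fa+(\tau^{T+1})$. At a boundary point this ideal cannot be generated
by $\tau^{T+1}$, so it is generated by an element of $\fa$. This gives
(1) and (2), and Lemma~\ref{lem:length} bounds the length.

If $\fa$ is homogeneous, then every polynomial in $x$ used above for
the strata, the charts and the generators of ideals can be taken
homogeneous. All centers are then invariant under scaling. So the
sequence for $\C^{n+1}$ descends from $\C^{n+1}\setminus\{0\}$ to
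$\PP^n$. This proves the first part of
Corollary~\ref{cor:projective}. For the second part, let $Z$ be the
cone over $Y$, and stop in \secref{sec:strata} just before blowing up
$\tilde S$ for $k=\dim Z$.

\subsubsection{Embedded resolution}

To obtain (3) we move $Y$ into general position by a map tangent to
the identity along $Z$. This combines the ideas of Kleiman's
transversality theorem \cite{kleiman} and of Tougeron's implicit
function theorem \cite{tougeron}.

Let $c$ be the codimension of $Y$. Using linear projections, choose
equations $f_i$ for $Y$ of degree at most $d$ whose Jacobian matrix
$df$ has rank $c$ on $Y\setminus Z$. Let $\fj$ be the ideal generated
by the $f_i$ and the $c\times c$ minors of $df$. Let $\fm$ be
generated by the $c\times c$ minors of the matrix $(f\,|\,df)$ that
involve its first column. By the effective Nullstellensatz
\cite{kollar}, $\fa^m\subset\fj$ for some $1\le m\le\poly(d)$. Apply
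\secref{sec:principal} to the product of $\fa$, $\fj$ and
$\fm+\fa^{m+1}\fj$, whose zero set is $Z$. We get a model $X$ on which
these three ideals are locally principal.

Let $\mathbf b$ be a column of generators of $\fa^{m+1}$. For a
constant matrix $B$ put $\Theta_B(x)=x+B\mathbf b(x)$. Let $\cY$ be the
closure, in the product of $X$ and the space of matrices, of
\begin{equation}
  \{(x,B):x\notin Z,\ \Theta_B(x)\in Y\}.
\end{equation}
It has pure codimension $c$. We claim that $\cY\to X$ is smooth at
every point $(p,B)$ with $p$ in the boundary.

Let $a$ generate $\fa$ at $p$, and put $b=a^{m+1}$. The vector
$U=B\mathbf b/b$ is regular and depends submersively on $B$. On $\cY$
each $f_i$ is divisible by $b$, while a generator of $\fj$ divides
$a^m$. So $\fj$ is generated at $p$ by a minor $\Delta_0$ of $df$, and
$b/\Delta_0$ vanishes at $p$. Take any $c\times c$ submatrix of $df$,
with determinant $\Delta$ and adjugate $\Phi$. Let $\mathbf f$ be the
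corresponding $c$-tuple of equations. After reordering the columns,
Taylor's formula gives
\begin{equation}\label{eq:taylor}
  \Phi\,\mathbf f(\Theta_B(x))=\Phi\,\mathbf f(x)+b\,(\Delta I_c\,|\,*)\,U+O(b^2).
\end{equation}
The entries $*$ are, up to sign, minors of $df$. The entries of all
the vectors $\Phi\,\mathbf f(x)$ generate $\fm$.

The left-hand side of \eqref{eq:taylor} vanishes on $\cY$. So on $\cY$
every element of $\fm$ is divisible by $b\Delta_0$. Hence $b\Delta_0$
generates the principal ideal $\fm+\fa^{m+1}\fj$ at $p$. Now take
$\Delta=\Delta_0$ and divide \eqref{eq:taylor} by $b\Delta_0$. We get
$c$ regular functions vanishing on $\cY$, whose differentials with
respect to $B$ are independent. This proves the claim.

By generic smoothness, for general $B$ the closure of
$\Theta_B^{-1}(Y)\setminus Z$ in $X$ is smooth along the boundary and
transversal to its strata. The map $\Theta_B$ is the identity modulo
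$\fa^2$. So it is \'etale along $Z$, and it induces an automorphism of
every infinitesimal neighborhood of $Z$. Since all centers lie over
$Z$, they can be transported by $\Theta_B$ one after another. We get a
new admissible sequence, whose pullback by $\Theta_B$ agrees with the
old one over a neighborhood of $Z$. It has the same length and log
discrepancies, and it satisfies (1), (2) and (3).

\subsection{Proof of Lemma~\ref{lem:game}}\label{sec:game-proof}

Let $h(v)$ be the sum of the coordinates of $v$ in the initial
basis. The sum of $h$ over the position increases at every move,
except when the number of vertices drops. So it suffices to bound $h$.

\subsubsection{A single form}

This is the rule of \cite{goward}. Rescale $\ell$ to be integral, with
values at most $L^2$ in absolute value. At a move put $P=\ell(u)$ and
$Q=-\ell(v)$. Neither number ever increases, even with deletions.
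Split the moves into maximal runs on which $P\ge Q$, or on which
$P<Q$. A run of the first kind creates no negative vertices. So each
vertex it creates is an old vertex plus at most
$P_{\rm first}/Q_{\rm last}$ old negative vertices. Thus the run
multiplies $\max h$ by at most $2P_{\rm first}/Q_{\rm last}$, and the
next run starts with $\max(P,Q)\le Q_{\rm last}$. Runs of the second
kind are similar. The product telescopes, so $h\le2^\rho L^2$, where
$\rho$ is the number of runs.

Suppose that $\max(P,Q)\le T$ at some move. From then on there are at
most $n+1$ moves with $P,Q>T/2$, since each of them lowers the number
of vertices with $|\ell|>T/2$. After these moves and at most one more
run, we have $\max(P,Q)\le T/2$. Hence $\rho=O(\log L)$.

\subsubsection{Several forms}

The support $I$ of $\omega=\ltop-\lbot$ in the initial basis shrinks
at most $n+1$ times. So it suffices to show that $\max h$ grows by a
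factor $\poly(L)$ while $I$ is fixed. Let $h_I$ be the sum of the
coordinates in $I$. The nonzero coefficients of $\omega$ are at least
$L^{-2}$, and $\omega\le2L$ on all vertices. So $h_I\le2L^3$ on all
vertices. Call a vertex \emph{null} if $h_I$ vanishes on it. All
active forms agree on the null vertices, which therefore play a game
with a single form and deletions. So their heights $h$ grow by a
factor $\poly(L)$, and $\poly(L)$ moves involve two of them.

There are also only $\poly(L)$ moves that lower the number of
vertices, increase $\sum h_I$, or change the set of active forms. Every
remaining move adds a null vertex to a non-null one and replaces the
latter. Consider a stretch of consecutive moves of this kind. If $v$
is replaced by $v+u$ with $u$ null and positive, then
$\lbot(v+u)<\lbot(u)$. So for the rest of the stretch this vertex
never maximizes $\lbot$, and only positive vertices can be added to
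it. This happens at most $L^2$ times. The opposite sign is symmetric.

Thus the total number of moves is $\poly(L)$. The maximum of $h/h_I$
over the non-null vertices increases only when a null vertex is added,
and then by at most the height of that vertex. The lemma follows.

\subsection{Boundedness of weights}\label{sec:weights}

We prove Proposition~\ref{prop:weights}. Fix a thread. To each of its
stages, except the last, attach the form $\ell$ and the denominator
$q$ from Lemma~\ref{lem:stage-end}. For the last stage take any form
that is active initially and at all its moves; then $q\le\mu$ by
\eqref{eq:galois}. There are at most $D$ stages, and
\begin{equation}\label{eq:prod-q}
  \prod q\le D.
\end{equation}
If $q=1$, then $u=e$ at every move by \eqref{eq:below-one}. Such a
stage creates no new weights. Unless it is the last one, it ends with
the same list of boundary weights as it started with. So only the
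stages with $q\ge2$ matter.

\subsubsection{Blocks of coordinates}

All weights lie in the cone $\sigma$ of \secref{sec:disc}. By
\eqref{eq:signs} we may assume $w_1\ge\dots\ge w_k$ on $\sigma$.
Moreover, for each $i$, either $w_i\ge Mw_{i+1}$ on $\sigma$, or
$2^lw_{i+1}\le w_i\le2^{l+1}w_{i+1}$ on $\sigma$ for some $2^l<M$. Cut
the coordinates into blocks at the indices of the first kind. Let
$\lambda_1\ge\dots\ge\lambda_s$ be the first coordinates of the
blocks, and put $\lambda_{s+1}=0$.

A \emph{gap} is a nonnegative difference $\delta$ of two forms of one
stage. By \secref{sec:disc} it is a linear function of the weight,
with nonnegative $R$-bounded coefficients. Its \emph{depth} is the
index of the first block meeting its support, or $\infty$ if
$\delta=0$. If $\delta$ has depth $a$, then block $a$ contributes at
least $nR\lambda_{a+1}$ to $\delta$, and the later blocks contribute
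at most this much. Putting $K=RM^n$, we get on $\sigma$
\begin{equation}\label{eq:gap}
  \lambda_{a+1}\le\delta\le nR\lambda_a,\qquad
  c\lambda_a\le\delta\le2^{n+1}c\lambda_a\quad\text{for some }c\ge1/K.
\end{equation}

We show by descending induction on $a$ that $\lambda_a\le\poly(D)$ on
all vertices. Assume this for $\lambda_{a+1}$. Call a vertex
\emph{low} if $\lambda_{a+1}(v)=0$, and \emph{high} otherwise. Put
\begin{equation}
  |v|=\lambda_a(v)+K\bigl(1+nR\lambda_{a+1}(v)\bigr).
\end{equation}
Among the vertices seen so far, let $B$ be the largest value of $|v|$
for a low vertex. Let $B'$ be the largest value of
$|v|/\lambda_{a+1}(v)$ for a high vertex. Both are $\poly(D)$ at
$p_1$, and we must show that they remain so.

\subsubsection{A telescoping quantity}

At the start of a stage, list the numbers
$\min(K,\max(1,\lambda_a(v)))$ for the vertices $v\ne e$ in increasing
order. Pad the list with copies of $K$ to get $m_1\le\dots\le m_n$. Let
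$m_i'$ be the same numbers for the next stage, or $m_i'=K$ if there is
no next stage.

\begin{Lem}\label{lem:masses}
  We have $m_i\le m_i'$. If $q\ge2$ and the stage creates a vertex
  $v^*$ with $0<\lambda_a(v^*)<K$, then $m_i\le\lambda_a(v^*)\le m_i'$
  for some $i$.
\end{Lem}
\begin{proof}
  This is clear if $q=1$ or if the stage is the last one. Otherwise
  $\ell$ vanishes on the final position. For $1\le\kappa<K$, suppose
  that exactly $i$ initial vertices other than $e$ satisfy
  $\lambda_a\le\kappa$. Let $\Lambda$ be the span of these vertices and
  $e$. Every vertex of the stage with $\lambda_a\le\kappa$ lies in
  $\Lambda$, and $\Lambda\cap\ker\ell$ has dimension $i$. So at most
  $i$ final vertices satisfy $\lambda_a\le\kappa$. This proves the
  first claim.

  Now let $v^*=u+v$ and $\kappa=\lambda_a(v^*)$, so that $i\ge1$ and
  $m_i\le\kappa$. If $m_i'<\kappa$, then $\Lambda\cap\ker\ell$ is
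  spanned by $i$ final vertices with $\lambda_a<\kappa$. Write them as
  nonnegative combinations of the position in which $v^*$ first
  appears. They do not involve $v^*$, and this position omits $u$ or
  $v$. So their span does not contain $\ell(u)v-\ell(v)u$. But this
  vector lies in $\Lambda\cap\ker\ell$, a contradiction.
\end{proof}

Put $G=\prod_im_i'/m_i$. The product of the numbers $G$ over all
stages is at most $K^n$. We claim that a stage with $q\ge2$ changes
$B$ and $B'$ subject to
\begin{equation}\label{eq:recursion}
  B_{\rm new}\le q^{O(1)}G\,B,\qquad
  B'_{\rm new}\le q^{O(1)}G\,B'+\poly(D)\,B_{\rm new}.
\end{equation}
By \eqref{eq:prod-q}, this will complete the induction on $a$.

\subsubsection{Two periods}

Call a move \emph{positive} if $\ell(u+v)>0$. Let $\delta=\ltop-\ell$
be the gap at such a move. By \eqref{eq:below-one} we have
$\delta(u+v)<1$. Also $\ltop(v)>-1$, so the form $\ell+\delta$ exceeds
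$-1$ on all vertices. Later moves only add vertices on which this form
is positive. Therefore
\begin{equation}\label{eq:floor}
  -\ell(v')<1+\delta(v')\qquad\text{for all vertices $v'$ from this move on.}
\end{equation}

The \emph{second period} of the stage begins with the first move at
which two conditions hold: the gap $\omega=\ltop-\lbot$ has depth
greater than $a$; and this move or an earlier one is positive, with
$\delta$ of depth greater than $a$. The moves before it form the
\emph{first period}.

\subsubsection{The first period}

Let $u\ne e$ be the positive end of the edge of a move in this
period. Then $\omega(u)<1$ by \eqref{eq:below-one}. Also $u$ was
created by a positive move of this stage, whose gap satisfies
$\delta(u)<1$. One of $\omega,\delta$ has depth at most $a$. By
\eqref{eq:gap}, $u$ is low and $\lambda_a(u)<K$. If $\lambda_a(u)>0$,
then $\delta$ has depth at least $a$. In this case \eqref{eq:gap} and
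\eqref{eq:floor} give
\begin{equation}\label{eq:drag}
  -\ell(v')<1+nR\lambda_{a+1}(v')+2^{n+1}\lambda_a(v')/\lambda_a(u)
\end{equation}
for all vertices $v'$ from the creation of $u$ on.

Every vertex created in this period has the form $v_0+u_1+\dots+u_l$.
Here $v_0$ is an initial vertex, the $u_\iota$ are positive ends of
edges added in this order, and $\ell$ is negative on all the earlier
partial sums. By Lemma~\ref{lem:masses} we can sort the summands with
$\lambda_a(u_\iota)>0$ into $n$ classes, so that
$m_i\le\lambda_a(u_\iota)\le m_i'$ in class $i$.

Let $v'$ be the partial sum to which the first summand of class $i$ is
added. Each summand raises $\ell$ by at least $1/q$, so at most
$-q\ell(v')$ summands remain. By \eqref{eq:drag} and $m_i'\le K$, the
whole class adds at most
\begin{equation}
  -q\ell(v')\,m_i'\le2^{n+1}q\,\frac{m_i'}{m_i}\,|v'|
\end{equation}
to $\lambda_a$. None of the summands changes $\lambda_{a+1}$. Taking
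the classes in order of first appearance, we see that the first period
multiplies $B$ and $B'$ by at most
$\prod_i(2^{n+2}qm_i'/m_i)$. Since $q\ge2$, this is $q^{O(1)}G$.

\subsubsection{The second period}

Now all active forms agree with $\ell$ on the low vertices. By
\eqref{eq:floor} and \eqref{eq:below-one}, their values there lie in
$[-1,1]\cap\frac1q\Z$. A low vertex can only be created from two low
vertices. So the low vertices play a game with a single form and
deletions. By Lemma~\ref{lem:game}, $B$ is multiplied by at most
$q^{O(1)}$.

On all vertices, the active forms are bounded in absolute value by
\begin{equation}
  1+\delta+\omega\le1+2nR\lambda_{a+1}.
\end{equation}
This is $\poly(D)$ by the inductive hypothesis. By \eqref{eq:galois}
their denominators are at most $D$. So Lemma~\ref{lem:game} shows that
the period has $\poly(D)$ moves. Adding two high vertices does not
increase $B'$, and adding a low vertex to a high one increases it by
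at most $B_{\rm new}$. This proves \eqref{eq:recursion}, and with it
Proposition~\ref{prop:weights} and Theorem~\ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{adj}
D.~Abramovich and A.~J. de~Jong.
\newblock Smoothness, semistability, and toroidal geometry.
\newblock {\em J. Algebraic Geom.}, 6:789--801, 1997.

\bibitem{bpr}
S.~Basu, R.~Pollack, and M.-F. Roy.
\newblock {\em Algorithms in real algebraic geometry}.
\newblock Springer, second edition, 2006.

\bibitem{bgmw}
E.~Bierstone, D.~Grigoriev, P.~Milman, and J.~W\l odarczyk.
\newblock Effective {H}ironaka resolution and its complexity.
\newblock {\em Asian J. Math.}, 15(2):193--228, 2011. arXiv:1206.3090.

\bibitem{bgmw2}
E.~Bierstone, D.~Grigoriev, P.~Milman, and J.~W\l odarczyk.
\newblock Effective resolution of singularities.
\newblock arXiv:2511.07639, 2025.

\bibitem{bm}
E.~Bierstone and P.~Milman.
\newblock Canonical desingularization in characteristic zero by blowing up the
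  maximum strata of a local invariant.
\newblock {\em Invent. Math.}, 128:207--302, 1997.

\bibitem{bn:ccs}
G.~Binyamini and D.~Novikov.
\newblock Complex cellular structures.
\newblock {\em Ann. of Math. (2)}, 190(1):145--248, 2019.

\bibitem{bn:yg}
G.~Binyamini and D.~Novikov.
\newblock The {Y}omdin-{G}romov algebraic lemma revisited.
\newblock {\em Arnold Math. J.}, 7, 2021.

\bibitem{blanco}
R.~Blanco.
\newblock Complexity of {V}illamayor's algorithm in the non-exceptional
  monomial case.
\newblock {\em Internat. J. Math.}, 20:659--678, 2009.

\bibitem{bp}
F.~Bogomolov and T.~Pantev.
\newblock Weak {H}ironaka theorem.
\newblock {\em Math. Res. Lett.}, 3:299--307, 1996.

\bibitem{goward}
R.~A. Goward, Jr.
\newblock A simple algorithm for principalization of monomial ideals.
\newblock {\em Trans. Amer. Math. Soc.}, 357:4805--4812, 2005.

\bibitem{gromov}
M.~Gromov.
\newblock Entropy, homology and semialgebraic geometry.
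\newblock {\em Ast\'erisque}, 145--146:225--240, 1987.

\bibitem{hironaka}
H.~Hironaka.
\newblock Resolution of singularities of an algebraic variety over a field of
  characteristic zero. {I}, {II}.
\newblock {\em Ann. of Math. (2)}, 79:109--326, 1964.

\bibitem{jung}
H.~W.~E. Jung.
\newblock Darstellung der {F}unktionen eines algebraischen {K}\"orpers zweier
  unabh\"angigen {V}er\"anderlichen $x,y$ in der {U}mgebung einer {S}telle
  $x=a$, $y=b$.
\newblock {\em J. Reine Angew. Math.}, 133:289--314, 1908.

\bibitem{kleiman}
S.~L. Kleiman.
\newblock The transversality of a general translate.
\newblock {\em Compositio Math.}, 28:287--297, 1974.

\bibitem{kollar}
J.~Koll\'ar.
\newblock Sharp effective {N}ullstellensatz.
\newblock {\em J. Amer. Math. Soc.}, 1:963--975, 1988.

\bibitem{lazarsfeld}
R.~Lazarsfeld.
\newblock {\em Positivity in algebraic geometry {II}}.
\newblock Springer, 2004.

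\bibitem{pr}
A.~Parusi\'nski and G.~Rond.
\newblock The {A}bhyankar-{J}ung theorem.
\newblock {\em J. Algebra}, 365:29--41, 2012.

\bibitem{teitelbaum}
J.~Teitelbaum.
\newblock The computational complexity of the resolution of plane curve
  singularities.
\newblock {\em Math. Comp.}, 54:797--837, 1990.

\bibitem{tougeron}
J.-C. Tougeron.
\newblock Id\'eaux de fonctions diff\'erentiables. {I}.
\newblock {\em Ann. Inst. Fourier}, 18:177--240, 1968.

\bibitem{villamayor}
O.~Villamayor.
\newblock Constructiveness of {H}ironaka's resolution.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 22:1--32, 1989.

\bibitem{wlodarczyk}
J.~W\l odarczyk.
\newblock Simple {H}ironaka resolution in characteristic zero.
\newblock {\em J. Amer. Math. Soc.}, 18:779--822, 2005.

\bibitem{wlodarczyk:cox}
J.~W\l odarczyk.
\newblock Cox rings of morphisms and resolution of singularities.
\newblock arXiv:2301.12452, 2023.

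\bibitem{yomdin}
Y.~Yomdin.
\newblock {$C^k$}-resolution of semialgebraic mappings.
\newblock {\em Israel J. Math.}, 57(3):301--317, 1987.

\end{thebibliography}

\end{document}
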